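\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hm}{\mathcal{H}^{m-1}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}
\title{Flexibility of the heat content in Euclidean space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a bounded, connected, open set in $\R^m$, $m\ge3$, with smooth boundary, and let $k\ge 2$. We show that an arbitrarily $C^k$-small change of $K$ has the following property. Every small deformation of the boundary outside a set of arbitrarily small area can be completed, on that set, to a deformation which preserves the heat content for all $t>0$. In particular, every convex body in $\R^m$ is a limit of strictly convex $C^k$ bodies, each lying in an infinite-dimensional family of non-congruent convex bodies with the same heat content and the same chord length distribution.
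\end{abstract}
\maketitle

\section{Introduction}

Let $p(x,y;t)=(4\pi t)^{-m/2}e^{-|x-y|^2/(4t)}$ be the heat kernel of $\R^m$. If a bounded open set $\Omega$ is initially at temperature $1$, and its complement at temperature $0$, then the heat remaining in $\Omega$ at time $t$ is the heat content
\[
H_\Omega(t)=\int_\Omega dx\int_\Omega dy\,p(x,y;t).
\]
For smooth $\partial\Omega$ there is a complete expansion
\begin{equation}\label{asym}
H_\Omega(t)\sim|\Omega|-\pi^{-1/2}\mathrm{Per}(\Omega)t^{1/2}+\sum_{j\ge3}\beta_jt^{j/2},\quad t\downarrow0,
\end{equation}
whose coefficients are local geometric invariants \cite{BG}. For arbitrary open sets in a manifold with Li-Yau bounds, van den Berg \cite{B} proved that $H_\Omega(t)$ is comparable to
\[
\int_\Omega dx\,\frac{\mu_\Omega(x;t^{1/2})}{|B(x;t^{1/2})|},\qquad\text{where }\mu_\Omega(x;R)=|B(x;R)\cap\Omega|.
\]
These results extract geometry from $H_\Omega$. Here we ask how much of the geometry of $\Omega$ the whole function $H_\Omega$ retains. Two sets are called \emph{isoheat} if their heat contents agree for all $t>0$.

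For convex sets this is Blaschke's question whether the distribution of chord lengths determines the set. Mallows and Clark \cite{MC} found two non-congruent convex polygons with the same distribution. Further pairs, for related distance distributions, were built by rearranging congruent pieces in \cite{C} and \cite{MN}. In the positive direction, generic polygons are determined within suitable classes of polygons (Waksman \cite{W}, O'Hara \cite{O2}). So are triangles and parallelograms (Endo, Gittins and Walker \cite{EGW}), and balls are determined as well \cite{O1}. The counterexamples just cited come in pairs, and rely on exact symmetries. We show that for $m\ge 3$ non-uniqueness needs no symmetry, occurs near every smooth domain, and involves almost the entire boundary.

Three elementary facts will be used. Put
\[
\theta_\Omega(x;r)=\Hm\{\omega\in\mathbb S^{m-1}:x+r\omega\in\Omega\},\qquad g_\Omega(r)=\int_\Omega dx\,\theta_\Omega(x;r).
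\]
\noindent(i) We have $H_\Omega(t)=(4\pi t)^{-m/2}\int_0^\infty dr\,r^{m-1}e^{-r^2/(4t)}g_\Omega(r)$. So two sets are isoheat if and only if they have the same function $g$. They then share $\int_\Omega dx\,\mu_\Omega(x;R)$ for every $R$, all Riesz energies, and the spherical means of $|\widehat{\mathbf 1_\Omega}|^2$, which are the data of small-angle scattering. If convex, they have the same chord length distribution (see \cite{O1}).

\noindent(ii) $\sup_r|g_\Omega(r)-g_{\Omega'}(r)|\le2\Hm(\mathbb S^{m-1})|\Omega\triangle\Omega'|$.

\noindent(iii) If $\partial\Omega$ is smooth, with outward unit normal $\nu$, then by the divergence theorem
\begin{equation}\label{div}
\theta_\Omega(x;r)=\int_{\{y\in\partial\Omega:|y-x|>r\}}dy\,\frac{(y-x)\cdot\nu(y)}{|y-x|^m}\quad\text{for almost every }r>0.
\end{equation}

\begin{definition}
Let $K$ be a bounded open set with $C^\infty$ boundary. For a $C^1$-small function $h$ on $\partial K$, $K_h$ is the bounded open set near $K$ with boundary $\{x+h(x)\nu(x):x\in\partial K\}$. We write $\|\cdot\|_n$ for the $C^n$ norm. For open $G\subset\partial K$, $C^n_0(G)$ is the closure of $C_c^\infty(G)$ in $C^n(\partial K)$.
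\end{definition}

\begin{theorem}\label{the1}
Let $m\ge3$, $k\ge2$, $\varepsilon>0$, and let $K\subset\R^m$ be bounded, connected and open, with $C^\infty$ boundary. There exist $h\in C^k(\partial K)$ with $\|h\|_k<\varepsilon$, an open set $G\subset\partial K$ with $\Hm(\partial K-G)<\varepsilon$, an integer $n\ge k$, a ball $\mathcal O$ about $0$ in $C_0^n(G)$, and a $C^1$ map $W:\mathcal O\to C^k(\partial K)$ with the following properties.
\begin{enumerate}
\item[\textup{(i)}] $W(0)=0$, and $W(z)$ vanishes on $G$ for every $z\in\mathcal O$.
\item[\textup{(ii)}] $H_{K_{h+z+W(z)}}(t)=H_{K_h}(t)$ for all $z\in\mathcal O$ and all $t>0$.
\item[\textup{(iii)}] The sets $K_{h+z+W(z)}$, $z\in\mathcal O$, are pairwise non-congruent.
\end{enumerate}
\end{theorem}

Thus, near $K_h$, the heat content places no restriction at all on the part $G$ of the boundary. Smooth convex bodies with positive curvature are dense among all convex bodies \cite[Section 3.4]{S}, and positive curvature is an open condition in $C^2$. This gives the following.

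\begin{corollary}\label{cor}
Let $m\ge3$ and $k\ge2$. Every convex body in $\R^m$ is a Hausdorff limit of $C^k$ convex bodies with positive curvature, each of which lies in an infinite-dimensional $C^1$ family of pairwise non-congruent bodies of the same kind, with the same heat content and the same chord length distribution.
\end{corollary}

The proof also shows that, up to finitely many conditions, the distance distribution can be varied at will.

\begin{theorem}\label{the2}
In Theorem \ref{the1} one can arrange that there are $r_1>\operatorname{diam}K_h-\varepsilon$ and a finite-dimensional subspace $\mathcal E\subset C^n[0,r_1]$ with the following property. For every sufficiently small $\varphi\in C^n[0,r_1]$ there is $h'\in C^k(\partial K)$, $\|h'\|_k<\varepsilon$, such that $g_{K_{h'}}-g_{K_h}$ vanishes on $[r_1,\infty)$, and its restriction to $[0,r_1]$ belongs to $\varphi+\mathcal E$.
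\end{theorem}

The data depend on one variable and the boundary on $m-1$ variables, but this count proves nothing by itself. The ball is determined by its heat content. Moreover, at any smooth set the linearisation of $\Omega\mapsto g_\Omega$ is infinitely smoothing at short distances (Lemma \ref{tame}(iii)), so no implicit function theorem with a finite loss of derivatives applies there. Our sets are of class $C^k$ for any prescribed finite $k$. We do not obtain $C^\infty$ boundaries, and the proof does not cover $m=2$.

Section \ref{sec2} contains the proofs of Theorems \ref{the1} and \ref{the2}. In Section \ref{sec3} we use the ball to show that $h$ cannot be omitted, and that the deformations are in general necessarily small.

\section{Proofs}\label{sec2}

We add to the boundary a few very weak edges, across which a derivative of high order jumps. A perturbation of the boundary at distance $r$ from an edge is then recorded in $g_\Omega$ near $r$, through an invertible Volterra operator. For $m\ge3$ the edges can be placed so that all unwanted interactions are smoothing. The Nash-Moser theorem then matches $g_\Omega$ up to a remainder at short distances. That remainder is about twice as smooth as the boundary, and is removed by Fredholm theory.

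The edges play the part of the reference wave in holography \cite{Ga}. Singularities of distance distributions were used for reconstruction in \cite{W,O2}. The use of the Nash-Moser theorem and an integral transform to deform a space while keeping a family of invariants fixed has a precedent in Guillemin's work on Zoll surfaces \cite{Gu}.

\subsection{Tame maps}
We use the terminology of Hamilton \cite{H}. Maps built from a function $v$ by differentiation, composition, inversion of diffeomorphisms and integration are smooth tame \cite[II.2]{H}. The smooth functions supported in a compact smooth domain form a tame space \cite[II.1.3]{H}. We need two theorems.

\smallskip\noindent(H1) If each member of a smooth tame family of linear maps is invertible, and the family of inverses is continuous and tame, then the family of inverses is smooth tame \cite[Theorem II.3.1.1]{H}.

\smallskip\noindent(H2) If a smooth tame map $\Psi$ between tame spaces is defined near $0$, $\Psi(0)=0$, and $D\Psi$ has a smooth tame family of right inverses, then $\Psi$ has a smooth tame right inverse near $0$ which fixes $0$ \cite[Theorem III.1.1.3]{H}.

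\smallskip
A smooth tame family $R(v)$ of linear maps is called \emph{smoothing} if there is a $c$ such that, for $v$ near $0$,
\[
\|R(v)e\|_n\le C_n(1+\|v\|_{n+c})\|e\|_c\quad\text{for all }n.
\]
An integral operator whose kernel is smooth, and is a smooth tame function of $v$, is smoothing. Composition on either side with a smooth tame linear family preserves this property. Neighbourhoods of $v=0$ will be reduced finitely many times without comment.

\subsection{Choice of chords}
Approximating a defining function of $K$ by a polynomial, we obtain $\Omega_0=K_{h_0}$, with $h_0$ smooth and $\|h_0\|_k<\varepsilon/2$, whose boundary $\Gamma$ is real analytic and semialgebraic. Since $\Gamma$ is compact, a line meets it in a finite set, and a plane meets it in a set of dimension at most $1$. Planes are always two-dimensional. For the dimension theory of semialgebraic sets see \cite{BCR}.

Let $\ell_y$ be the normal line to $\Gamma$ at $y$. If $x\in\Gamma\cap\ell_y$ and $x\ne y$, then $|x-y|$ is bounded below by a positive constant. Hence the set
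\[
\mathcal N=\{x\in\Gamma:\ell_x=\ell_y\text{ for some }y\ne x\}
\]
of end points of double normals is closed.

We may assume that $\mathcal N$ has measure zero. Indeed, the Gauss curvature is non-zero almost everywhere, by analyticity. So by Sard's theorem, for almost every $x$ there are only finitely many $y$ with $T_y\Gamma=T_x\Gamma$. For an invertible linear map $M$, the points $Mx,My$ are the ends of a double normal of $M\Gamma$ only if $T_y\Gamma=T_x\Gamma$ and $M^TM(x-y)\perp T_x\Gamma$. For fixed $x\ne y$ this holds for a null set of $M$. By Fubini's theorem we may replace $\Gamma$ by a suitable $M\Gamma$, with $M$ close to the identity.

The set $\{(x,y)\in\Gamma^2:x\in\ell_y\}$ has dimension at most $m-1$. So the points of $\Gamma$ which lie on infinitely many normal lines form a semialgebraic set of dimension at most $m-2$. Points outside its closure and outside $\mathcal N$ are called \emph{ordinary}. They form an open set of full measure.

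Put $\rho(x)=\max_{y\in\Gamma}|x-y|$, and let $P,P'\in\Gamma$ realise the diameter $d$. Then $P'$ is the only point of $\Gamma$ farthest from $P$. The Hessian of $\frac12|x-y|^2$ on $\Gamma^2$ at $(P,P')$ is negative semi-definite, and its mixed block is invertible. So its diagonal blocks are negative definite. Hence there are neighbourhoods $V,V'\subset\Gamma$ of $P,P'$, with disjoint closures of arbitrarily small area, and a number $d_0<d$, such that for $x\in\overline V$:
\begin{itemize}
\item $\rho(x)>d_0$, and $\{y\in\Gamma:|x-y|\ge d_0\}\subset V'$;
\item this set contains exactly one critical point of $|x-\cdot|$, namely a non-degenerate maximum $f(x)$;
\item the outward normal ray at $x$ meets $\overline{\Omega_0}$ only at $x$.
\end{itemize}
By \eqref{div} and the Morse lemma, for $x\in\R^m$ near $\overline V$ and $r\ge d_0$,
\begin{equation}\label{top}
\theta_{\Omega_0}(x;r)=(\rho(x)-r)_+^{(m-1)/2}a_*(x,r),\qquad a_*(x,\rho(x))>0,
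\end{equation}
with $a_*$ smooth. This formula is unaffected by small perturbations of $\Gamma$ outside $V'$. Since $\{\rho=d\}\subset\mathcal N$, we can fix an ordinary point $x_*\in V$ for which $d-\rho(x_*)$ and the area of $\{\rho\ge\rho(x_*)\}$ are as small as we wish.

A \emph{flag} is a pair $(y,E)$, where $y\in\Gamma$ and $E$ is a plane containing $\ell_y$. Flags form a manifold of dimension $2m-3$. Two flags $(x,\Pi)$ and $(y,E)$ are \emph{linked} if $y\in\Pi$ and $x\in E$. The flag $(x,\Pi)$ is \emph{free} if there is no $y\in\Gamma\cap\Pi$ with $y\ne x$ and $x\in\ell_y$. Being free, and not being linked, are open conditions.

A \emph{probe} consists of a flag $(y,E)$, a compact arc $A\subset E\cap V$, and an interval $I$, with the following properties.
\begin{itemize}
\item $E$ is transversal to $\Gamma$ along $A$, and $x\mapsto|x-y|$ is a diffeomorphism from $A$ onto $I$.
\item For $x\in A-\{y\}$ we have $y\notin\ell_x$, and the plane $\Pi_x$ through $\ell_x$ and $y$ gives a free flag $(x,\Pi_x)$.
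\end{itemize}
We allow $I=[0,l]$. In that case $y$ is an end point of $A$, we put $\Pi_y=E$, and we require $(y,E)$ to be free.

\begin{lemma}\label{probes}
There are numbers $d_0<r_-<r_*<\rho(x_*)<r_1$, a compact arc $A_*\subset V$ of ordinary points which $\rho$ maps diffeomorphically onto $I_*=[r_-,r_1]$, and probes $(y_j,E_j,A_j,I_j)$, $0\le j\le N$, with the following properties.
\begin{enumerate}
\item[\textup{(i)}] $I_0=[0,l]$ with $l$ arbitrarily small, and $0\notin I_j$ for $j\ge1$. The interiors of the $I_j$ relative to $[0,\infty)$ cover $[0,r_*]$, and $\rho<r_1$ on each $A_j$.
\item[\textup{(ii)}] If $i\in\{*,0,\dots,N\}$ and $j\ne i$, then $(y_j,E_j)$ is not linked to $(x,\Pi_x)$ for any $x\in A_i$. On $A_*$, $\Pi_x$ denotes the plane through $\ell_x$ and $f(x)$.
\item[\textup{(iii)}] The points $y_j$ are distinct and ordinary, and their affine span is $\R^m$.
\end{enumerate}
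\end{lemma}

\begin{proof}
Since $x_*\notin\mathcal N$, the tangential gradient of $\rho$ at $x_*$ is non-zero. Let $A_*$ be a short arc of $\Gamma\cap\Pi_{x_*}$ around $x_*$, and choose $r_*\in(r_-,\rho(x_*))$.

As $x_*$ is ordinary, all but finitely many planes through $\ell_{x_*}$ give free flags. One such flag, with a short arc starting at $x_*$, is a probe with $I=[0,l]$.

Let $0<r\le r_*$. Regard $x_*\pm r\nu(x_*)$ as the poles of the sphere $\partial B(x_*;r)$. Since $\Omega_0$ is connected, it meets this sphere, and its closure omits the pole $x_*+r\nu(x_*)$. So an open set of meridians meet $\Gamma$ away from the poles. Discard the finitely many meridians whose planes are not free. Along the others $\Gamma$ is transversal to the sphere. By Sard's theorem one of them crosses $\Gamma$ transversally, at a point $y$ say. With $\omega=(y-x_*)/r$, this means that
\[
\nu(x_*)\cdot\nu(y)-(\nu(x_*)\cdot\omega)(\nu(y)\cdot\omega)\ne0 .
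\]
This condition is symmetric in $x_*$ and $y$. So in the plane $E$ through $\ell_y$ and $x_*$, the circle of radius $r$ about $y$ crosses $\Gamma$ transversally at $x_*$. A short arc of $E\cap\Gamma$ around $x_*$ therefore gives a probe with $r$ in the interior of $I$. By compactness we obtain (i). Repeating probes if necessary, we may assume that $N\ge m$.

For fixed $i$, consider the semialgebraic set of flags $(y,E)$ linked to $(x,\Pi_x)$ for some $x\in A_i$. The pairs $(x,y)$ with $x\in A_i$ and $y\in\Gamma\cap\Pi_x$ form a set of dimension at most $2$. If $x\notin\ell_y$, then $E$ is determined by $(x,y)$. For each $x$ only finitely many of these $y$ satisfy $x\in\ell_y$, because $(x,\Pi_x)$ is free or $x$ is ordinary. Hence the set of linked flags has dimension at most
\[
\max\{2,m-1\}<2m-3 .
\]
Now move the flags $(y_j,E_j)$ slightly, one at a time. The arc $A_j$ follows its flag, with $I_j$ fixed. At the $j$th step we obtain (ii) for this $j$, and put $y_j$ in general position. If the step is small enough, the open conditions obtained earlier persist.
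\end{proof}

Choose an open set $G_0\subset\Gamma$ with smooth boundary whose closure avoids
\[
\overline V\cup\overline{V'}\cup\mathcal N\cup\{\rho\ge r_1\}\cup\{x:y_j\in\ell_x\text{ for some }j\}.
\]
The last of these sets is finite and contains the $y_j$. So $\Gamma-G_0$ can be given arbitrarily small area.

\subsection{The edges and the linearised problem}
Identify $\Gamma$ with $\partial K$ by normal projection, and let $\mathbf n$ be the normal field of $\partial K$, regarded as a transversal field on $\Gamma$. For a function $v$ on $\Gamma$ put
\[
\gamma_v(x)=x+v(x)\mathbf n(x),\qquad \Omega_v=K_{h_0+v}.
\]
Let $J_v(x)>0$ be the Jacobian of $(x,s)\mapsto x+s\mathbf n(x)$ at $s=v(x)$.

Near $y_j$ take coordinates $\sigma=(\sigma_1,\sigma')$ on $\Gamma$ by projecting onto the tangent space, with the $\sigma_1$-axis in $E_j$. For $x\in A_j-\{y_j\}$, the derivative of $|x-\cdot|$ at $y_j$ vanishes in the $\sigma'$ directions. By freeness it is non-zero in the $\sigma_1$ direction, and we orient the axis so that it is positive. For $j\ge1$ we replace $\sigma_1$ by $\sigma_1-\Lambda|\sigma'|^2$, with $\Lambda$ large. Then, for every $x\in A_j$, $y_j$ is a non-degenerate minimum of $|x-\cdot|^2$ on a small piece $\Sigma_j$ of $\{\sigma_1=0\}$. For $j=0$ this holds because $l$ is small.

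Let $\psi_j(x)=\operatorname{dist}(x,\Sigma_j)$, and $\psi_*=\rho$. For every $i$, $\psi_i$ maps $A_i$ diffeomorphically onto $I_i$. At $x\in A_i$ its tangential gradient is non-zero and parallel to $\Pi_x$. For $i=0$ derivatives at $\Sigma_0$ are taken from the side $\sigma_1\le0$, which contains $A_0$.

Choose compact smooth domains $U_i\subset V$ in thin neighbourhoods of the arcs $A_i$, as follows. For $1\le i\le N$, $U_i$ is a neighbourhood of $A_i$. The domain $U_0$ is a relative neighbourhood of $A_0$ in $\{\sigma_1\le0\}$, and $U_*$ is a relative neighbourhood of $A_*$ in $\{\rho\le r_1\}$. The $U_i$ may overlap.

Define the edges by
\[
b_j=\delta\,(\sigma_1)_+^{\kappa_j}\zeta_j,\qquad \kappa_j=k+1+j,\qquad b=\sum_{j=0}^Nb_j\in C^k(\Gamma).
\]
Here $\zeta_j\ge0$ is smooth, $\zeta_j(y_j)=1$, and $\zeta_j$ is supported within $\delta'$ of $y_j$. We take $\delta'$ and the thickness of the $U_i$ small, and then $\delta>0$ small. Put $S_j=\Omega_{b_j}-\Omega_0$ and $S=\bigcup_jS_j$.

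Let $Z$ be the space of smooth functions supported in $\overline{G_0}$. Let $X$ be the product of $Z$ and the spaces of smooth functions supported in the $U_i$. We denote an element of $X$, and the sum of its components, by the same letter $v$. Its $Z$-component is $z$. Let $Y$ be the space of smooth functions on $\R$ supported in $[0,r_1]$.

For $v\in X$ we have $bv=0$, so $\Omega_{b+v}$ is the disjoint union of $\Omega_v$ and $S$, up to a null set. Hence
\begin{equation}\label{Phi}
\Phi(v):=g_{\Omega_{b+v}}-g_{\Omega_b}=\Phi_0(v)+\Phi_1(v),
\end{equation}
where
\[
\Phi_0(v)=g_{\Omega_v}-g_{\Omega_0},\qquad \Phi_1(v)=2\int dx\,(\mathbf 1_{\Omega_v}-\mathbf 1_{\Omega_0})(x)\,\theta_S(x;\cdot).
\]
Testing against functions of $r$ gives $\Phi_i(v+w)-\Phi_i(v)=\int_0^1d\tau\,L_i(v+\tau w)w$ for $i=0,1$. Here $L_1=\sum_jL_{1,j}$, and
\begin{align*}
L_0(v)w(r)&=2\int_\Gamma dx\,w(x)J_v(x)\,\theta_{\Omega_v}(\gamma_v(x);r),\\
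L_{1,j}(v)w(r)&=2\int_\Gamma dx\,w(x)J_v(x)\,\theta_{S_j}(\gamma_v(x);r).
\end{align*}

\begin{lemma}\label{kernel}
Let $\beta_j=\kappa_j+(m-2)/2$. For $j\ge1$ and $x\in\R^m$ near $A_j$,
\begin{equation}\label{kj}
\theta_{S_j}(x;r)=(r-\psi_j(x))_+^{\beta_j}a_j(x,r).
\end{equation}
For $j=0$ let $x=\bar x+s\mathbf e$, where $\bar x\in\Sigma_0$ is near $y_0$, $0\le s\le2l$, and $\mathbf e$ is a unit normal to $\Sigma_0$ within angle $\pi/4$ of the negative $\sigma_1$-axis. Then
\begin{equation}\label{k0}
\theta_{S_0}(x;r)=r^{\kappa_0-1}(1-s/r)_+^{\beta_0}a_0(\bar x,\mathbf e,s/r,r).
\end{equation}
The $a_j$ are smooth, $a_0$ being so on $0\le s/r\le1$, $r\ge0$. At $r=\psi_j(x)$ they are non-negative, and positive if $x\in A_j$.
\end{lemma}

\begin{proof}
Parametrise $S_j$ by $y=\gamma_{\tau b_j}(\sigma)$, with $\sigma_1\ge0$ and $0\le\tau\le1$. Then $dy=\sigma_1^{\kappa_j}\alpha\,d\sigma\,d\tau$, where $\alpha\ge0$ is smooth and is positive at $\sigma=0$. The function $r^{m-1}\theta_{S_j}(x;r)$ is the density of the image of this measure under $y\mapsto|x-y|$.

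Let $j\ge1$, and fix $\tau$. The distance has positive $\sigma_1$-derivative. Its restriction to $\{\sigma_1=0\}$ has one critical point, a non-degenerate minimum with value $\psi_j(x)$. So the density is smooth for $r>\psi_j(x)$. Near the minimum the Morse lemma gives coordinates $\eta$, depending smoothly on $(x,\tau)$, such that $\eta_1/\sigma_1$ is smooth and positive and
\[
|x-y|=\psi_j(x)+\eta_1+|\eta'|^2,\qquad\eta'\in\R^{m-2}.
\]
The density at $r=\psi_j(x)+\lambda$ is therefore $\lambda_+^{\beta_j}$ times a smooth even function of $\lambda^{1/2}$. By Whitney's theorem on even functions, this factor is smooth in $\lambda$. This proves \eqref{kj}.

For $j=0$ the left-hand side of \eqref{k0} vanishes for $r\ge3l$. For $r\le 3l$ substitute $\sigma=\sigma(\bar x)+r\eta$ and $s=ur$. The function $|x-y|^2/r^2$ is smooth in $(\bar x,\mathbf e,u,r,\eta,\tau)$ up to $r=0$. At $r=0$ it is the squared distance from $u\mathbf e$ to a point of a tangent half-space. So for small $l$ and $0\le u\le1$, the level $1$ is regular, both on $\{\eta_1\ge0\}$ and on $\{\eta_1=0\}$, except at $u=1$, $\eta=0$. There we have a boundary minimum of the type just treated, and the minimum value of $|x-y|/r$ is $u$. The previous argument applies, and the substitution contributes the factor $r^{\kappa_0+m-2}$.
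\end{proof}

On $U_i$ put $\psi_{i,v}=\psi_i\circ\gamma_v$. These are smooth tame functions of $v$. For $i=0$ this is because $v$ vanishes on $\Sigma_0\cap U_0$, so that $\gamma_v(x)-\bar x$ is $\sigma_1$ times a smooth non-vanishing vector. Thus $\bar x$, $\mathbf e$ and $s=\psi_{0,v}$ are smooth up to $\sigma_1=0$. Similarly $v$ vanishes on $U_*\cap\{\rho=r_1\}$, and near this set $r_1-\psi_{*,v}$ is a positive multiple of $r_1-\rho$.

Choose smooth functions $\chi_i\ge0$ on $U_i$, equal to $1$ near $A_i$. We require them to vanish near $\partial U_i$, except along $\{\sigma_1=0\}$ for $i=0$, and along $\{\rho=r_1\}$ for $i=*$. For $\phi\in Y$ supported in $I_i$ define
\[
\mathcal C_i(v)\phi=\chi_i\cdot\phi(\psi_{i,v}).
\]
This is a smooth function supported in $U_i$.

\begin{lemma}\label{tame}
\textup{(i)} $L_0(v)$ and $L_1(v)$ are smooth tame families from $X$ to the smooth functions on $[0,\infty)$ which vanish for $r\ge r_1$. Moreover $L_1(v)$ takes values in $Y$.

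\textup{(ii)} $L_0\mathcal C_i$ is smoothing for $i\ne*$, and $L_{1,j}\mathcal C_i$ is smoothing for $j\ne i$.

\textup{(iii)} There is $r_0\in(0,d_0)$ such that $\theta_{\Omega_v}(\gamma_v(x);r)$ is smooth on $\Gamma\times[0,r_0]$, and is a smooth tame function of $v$ near $0$ in $C^\infty(\Gamma)$.
\end{lemma}

\begin{proof}
Insert \eqref{div} into $L_0$. This gives an integral over $\{(x,y):D_v>r\}$, where $D_v=|\gamma_v(x)-\gamma_v(y)|$. Decompose it by a partition of unity. On a piece where $D_v$ can be taken as a coordinate, the integral is a smooth tame function of $(v,w)$. Suppose that $\psi_{i,v}$ can be taken as a second coordinate. Then the contribution of $w=\mathcal C_i\phi$ is $\int d\lambda\,\phi(\lambda)q_v(\lambda,r)$, with $q_v$ smooth and smooth tame in $v$. So this contribution is smoothing.

Near the diagonal use polar coordinates $y=x+s\omega$ in a chart. Then $D_v/s$ is smooth and positive. Since $(\gamma_v(y)-\gamma_v(x))\cdot\nu=O(s^2)$, the integrand is a smooth multiple of $ds\,d\omega\,dx$. So $(x,\omega,D_v)$ are admissible coordinates. This also proves (iii), because the integral in \eqref{div} over the whole boundary equals $\frac12\Hm(\mathbb S^{m-1})$.

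Away from the diagonal, the critical points of $D_0$ are the double normals. The arcs and $\overline{G_0}$ avoid $\mathcal N$. For $x\in A_i$, the differentials of $D_0$ and $\psi_i$ are dependent at $(x,y)$ only if $x\in\ell_y$ and $y\in\Pi_x$. For $i\ne*$ this is excluded by freeness. These conditions persist on the $U_i$ for small $v$.

For $L_{1,j}$, parametrise $S_j$ as in Lemma \ref{kernel}, and argue in the same way, keeping $\sigma_1$ and $\tau$ among the coordinates. For $x\in A_i$, the differentials of $|x-y|$ and $\psi_i$ on $\Gamma\times\Sigma_j$ are dependent at $(x,y_j)$ exactly when $(x,\Pi_x)$ and $(y_j,E_j)$ are linked. For $i\ne j$ this is excluded by Lemma \ref{probes}(ii). If $x\in\overline{G_0}$, or $x\in A_j$ with $j\ge1$, then $y_j\notin\ell_x$, so the distance has non-zero differential in $x$. All these contributions vanish near $r=0$.

There remains the interaction of $U_0$ with $S_0$. Take coordinates $(\psi_{0,v},x')$ on $U_0$. By \eqref{k0} the contribution has the form
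\begin{equation}\label{zero}
r^{\kappa_0}\int_0^1du\,(1-u)^{\beta_0}\int dx'\,\tilde a_v(u,r,x')\,w(ur,x'),
\end{equation}
with $\tilde a_v$ smooth and smooth tame in $v$. It is flat at $r=0$ because $w$ is flat at $\Sigma_0$.

Finally, no distance occurring in these integrals exceeds $r_1$. On $G_0$ and on $U_i$, $i\ne *$, this follows from the strict inequality $\rho<r_1$. On $U_*$ we have $\psi_{*,v}\le r_1$. Also $|x-y_j|<\rho(x)$ on $A_*$, since $y_j=f(x)$ would give linked flags.
\end{proof}

Fix a smooth function $\chi$ on $[0,\infty)$, equal to $1$ near $0$ and supported in $[0,r_0)$. By Lemma \ref{tame},
\[
\widetilde\Phi=(1-\chi)\Phi_0+\Phi_1
\]
is a smooth tame map from a neighbourhood of $0$ in $X$ to $Y$. Its derivative is $L=(1-\chi)L_0+L_1$.

\subsection{A right inverse}
In the next lemma $\mathcal F$ is the space of smooth functions on an interval $[0,s_0]$ which are flat at $0$.

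\begin{lemma}\label{volt}
Let $2\beta$ be a positive integer, and let $\mu\in\R$. Let $\alpha_v\in C^\infty([0,1]\times[0,s_0])$ be a smooth tame function of $v$, with $\alpha_v(1,s)>0$. Then
\begin{equation}\label{T}
T(v)\phi(s)=s^\mu\int_0^1du\,(1-u)^\beta\alpha_v(u,s)\phi(us)
\end{equation}
is invertible on $\mathcal F$, with a smooth tame family of inverses. If $0<s_1<s_2<s_0$, then the map $e\mapsto(T(v)^{-1}e)|_{[s_2,s_0]}$ is smoothing on functions supported in $[0,s_1]$.
\end{lemma}

\begin{proof}
Multiplication by a power of $s$, differentiation, and the half-integral $e\mapsto\int_0^sd\lambda\,(s-\lambda)^{-1/2}e(\lambda)$ are tame automorphisms of $\mathcal F$. So we may assume that
\[
T\phi(s)=\int_0^sd\lambda\,(s-\lambda)^\beta\alpha_v(\lambda/s,s)\phi(\lambda).
\]
If $\beta$ is not an integer, apply the half-integral. This replaces $\beta$ by $\beta+\frac12$, and $\alpha_v$ by
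\[
\int_0^1d\tau\,(1-\tau)^{-1/2}\tau^\beta\alpha_v(u/\eta,\eta s),\qquad\eta=u+\tau(1-u).
\]
The new function is positive at $u=1$. Its derivatives $(u\partial_u)^i\partial_s^j$ are bounded, with tame estimates.

Now differentiate $\beta+1$ times and divide by $\beta!\,\alpha_v(1,s)$. The equation $T\phi=e$ becomes
\begin{equation}\label{second}
\phi+\mathcal K\phi=e_1,\qquad \mathcal K\phi(s)=\int_0^1du\,q_v(u,s)\phi(us),
\end{equation}
where $q_v$ satisfies bounds of the same kind.

Choose $n_0$ with $\sup|q_v|\le(n_0+1)/2$. Then $\mathcal K$ has norm at most $\frac12$ with respect to $\sup_ss^{-n_0}|\phi(s)|$. So $I+\mathcal K$ is injective, and $\|\phi\|_0\le C\|e_1\|_{n_0}$. For $n\ge n_0$, the term of $\partial_s^n\mathcal K\phi$ containing $\phi^{(n)}$ is $\int du\,u^nq_v\phi^{(n)}(us)$. It is bounded by $\frac12\sup|\phi^{(n)}|$. By interpolation the other terms are bounded by $C_n(\|\phi\|_{n-1}+\|v\|_{n+c}\|\phi\|_0)$, with $c$ independent of $n$.

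Hence, on the $C^n$ closure of $\mathcal F$, $I+\mathcal K$ is the sum of an invertible operator and a compact operator. Being injective, it is invertible. Interpolating once more gives
\[
\|\phi\|_n\le C_n\big(\|e_1\|_n+\|v\|_{n+c}\|e_1\|_{n_0}\big).
\]
Continuity in $(v,e)$ follows from these bounds, the Arzel\`a-Ascoli theorem and uniqueness. So (H1) applies.

If $e$ is supported in $[0,s_1]$, then $e\mapsto e_1|_{[s_2,s_0]}$ is smoothing. We have $\mathcal K\phi(s)=s^{-1}\int_0^sd\lambda\,q_v(\lambda/s,s)\phi(\lambda)$, and for $s\ge s_2$ all $s$-derivatives of this kernel are bounded. So
\[
\|\mathcal K\phi\|_{C^n[s_2,s_0]}\le C_n\big(\|\phi\|_{C^{n-1}[s_2,s_0]}+(1+\|v\|_{n+c})\|\phi\|_0\big).
\]
The last assertion follows from \eqref{second} by induction on $n$.
\end{proof}

\begin{lemma}\label{param}
There is a smooth tame family $Q(v):Y\to X$, with zero $Z$-component, such that $R(v)=L(v)Q(v)-I$ is smoothing.
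\end{lemma}

\begin{proof}
Let $0\le j\le N$. Use \eqref{kj} or \eqref{zero}, and integrate over the level sets of $\psi_{j,v}$. On $I_j$, the operator $L_{1,j}\mathcal C_j$ is then an operator $T_j$ of the form \eqref{T}, in the variable $s=r-\min I_j$. The positivity of $\alpha_v(1,s)$ follows from Lemma \ref{kernel}.

Let $e\in Y$ be supported in a fixed compact subset of the relative interior of $I_j$. Put $Q_je=\mathcal C_j(\zeta T_j^{-1}e)$. Here $\zeta$ is a cut-off which vanishes near $\max I_j$, and equals $1$ from $\min I_j$ to a point beyond that compact set.

To the left of $I_j$ we have $L_{1,j}Q_je=0$. On $I_j$,
\[
L_{1,j}Q_je-e=-T_j\big((1-\zeta)T_j^{-1}e\big),
\]
which is smoothing by Lemma \ref{volt}. To the right of $I_j$ the kernel is smooth on the support of $\zeta$. The other terms of $LQ_j$ are smoothing by Lemma \ref{tame}(ii). Hence $LQ_j-I$ is smoothing on these $e$. By a partition of unity there are $r_{**}>r_*$ and a family $Q'$ such that $LQ'-I$ is smoothing on functions in $Y$ supported in $[0,r_{**}]$.

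By \eqref{top}, the operator $L_0\mathcal C_*$ is, on $I_*$, an operator $T_*$ of the form \eqref{T} in the variable $s=r_1-r$. Put $Q_*e=\mathcal C_*(\zeta_*T_*^{-1}(e|_{I_*}))$, where $\zeta_*=1$ on $[r_*,r_1]$ and $\zeta_*=0$ near $r_-$. Since $T_*$ is a Volterra operator, $L_0Q_*e=e$ on $[r_*,r_1]$. By Lemma \ref{tame}(ii), $L_1Q_*$ is smoothing. So the restriction of $R_*e=e-LQ_*e$ to $[r_*,r_1]$ is smoothing.

Let $\zeta'$ equal $1$ near $[0,r_*]$ and vanish for $r\ge r_{**}$. Then $Q=Q_*+Q'\zeta'R_*$ satisfies
\[
LQ-I=(LQ'-I)\zeta'R_*-(1-\zeta')R_*,
\]
and both terms are smoothing.
\end{proof}

Let $Y^n$ be the closure of $Y$ in $C^n[0,r_1]$. It has finite codimension. Put $Z^n=C_0^n(G_0)$.

\begin{lemma}\label{NM}
There are a finite-dimensional space $Y_0\subset Y$, and smooth tame maps $(e,z)\mapsto\mathbf v(e,z)\in X$ and $(e,z)\mapsto\xi(e,z)\in Y_0$, defined near $0$ in $Y\times Z$ and vanishing at $0$, such that $\mathbf v(e,z)$ has $Z$-component $z$ and
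\begin{equation}\label{solve}
\widetilde\Phi(\mathbf v(e,z))+\xi(e,z)=e .
\end{equation}
\end{lemma}

\begin{proof}
Let $c$ be the constant in the smoothing estimate for $R$. For $v$ near $0$ the maps $R(v):Y^c\to Y^{c+1}$ are uniformly bounded and strongly continuous in $v$. The inclusion $Y^{c+1}\subset Y^c$ is compact. So $R(v)$ is compact on $Y^{c+1}$, and norm continuous in $v$.

Since $Y$ is dense, there is a finite-rank operator $F$ on $Y^{c+1}$, with range $Y_0\subset Y$, such that $I+R(0)+F$ is invertible. Then $I+R(v)+F$ is invertible for $v$ near $0$. If $e\in Y$ and $u=(I+R(v)+F)^{-1}e$, then $u=e-R(v)u-Fu$. Hence $u\in Y$, and
\[
\|u\|_n\le\|e\|_n+C_n(1+\|v\|_{n+c})\|e\|_{c+1}.
\]
Continuity follows by interpolation. By (H1) the inverses form a smooth tame family on $Y$.

Consider $\Psi(v,\xi)=(\widetilde\Phi(v)+\xi,z)$, mapping a neighbourhood of $0$ in $X\times Y_0$ to $Y\times Z$. A smooth tame right inverse of $D\Psi$ is
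\[
(\dot e,\dot z)\mapsto(Q(v)u+\dot z,\,Fu),\qquad u=(I+R(v)+F)^{-1}(\dot e-L(v)\dot z).
\]
Now apply (H2).
\end{proof}

\subsection{Short distances}
It remains to deal with the term $\Phi-\widetilde\Phi=\chi\Phi_0$.

\begin{lemma}\label{double}
There is a constant $c$ such that, for all large integers $a$, $\chi\Phi_0$ extends to a $C^1$ map from a neighbourhood of $0$ in $C^a(\Gamma)$ to $C^{2a-c-1}[0,r_1]$.
\end{lemma}

\begin{proof}
Write $\Phi_2=\chi\Phi_0$. By Lemma \ref{tame}(iii), $D\Phi_2(v)w=\int_\Gamma dx\,w(x)q_v(x,\cdot)$, where $q_v$ is a smooth tame function of $v\in C^\infty(\Gamma)$. So there is a $c$ such that, for $j\le2$, small $\|v\|_c$ and bounded $\|w_i\|_c$,
\begin{equation}\label{multi}
\|D^{j+1}\Phi_2(v)(w,w_1,\dots,w_j)\|_n\le C_n\|w\|_0\Big(1+\|v\|_{n+c}+\sum_i\|w_i\|_{n+c}\Big).
\end{equation}
By the symmetry of derivatives, any of the arguments can play the part of $w$.

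Let $n=2a-c-1$. Take the usual smoothing operators $\mathcal S_\lambda$, $\lambda\ge1$, on $\Gamma$. They tend to the identity on $C^\infty(\Gamma)$, are uniformly bounded on $C^a(\Gamma)$, and satisfy
\[
\|\partial_\lambda\mathcal S_\lambda w\|_0\le C\lambda^{-a-1}\|w\|_a,\qquad\|\mathcal S_\lambda w\|_{n+c}\le C\lambda^{a-1}\|w\|_a .
\]
Let $v,w_1,w_2$ be smooth, with $\|v\|_a$ small and $\|w_i\|_a\le1$. The $\lambda$-derivative of $D^2\Phi_2(\mathcal S_\lambda v)(\mathcal S_\lambda w_1,\mathcal S_\lambda w_2)$ has three terms, each with one differentiated argument. Using that argument as $w$ in \eqref{multi}, we bound each term in $C^n$ by $C\lambda^{-2}$. Integration over $[1,\infty)$ gives
\[
\|D^2\Phi_2(v)(w_1,w_2)\|_n\le C .
\]
Also $D\Phi_2(0)$ is bounded from $C^0$ to $C^n$. So $\Phi_2$ and $D\Phi_2$ are Lipschitz in the stated norms, and extend by density.
\end{proof}

\subsection{Proofs of the theorems}\

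\noindent\emph{Proof of Theorem \ref{the1}.}
The tame estimates for $\mathbf v,\xi$ and their first two derivatives have a loss $c'$ independent of the norm. So for every large $n$ these maps extend to $C^1$ maps on a ball $\mathcal B$ about $0$ in $Y^n\times Z^n$, with $\mathbf v$ taking values in $C^a(\Gamma)$, $a=n-c'$. Fix $n$ so large that Lemma \ref{double} applies, $a\ge\kappa_N$, and $2a-c-1\ge n+1$. We take $\delta$ and $\mathcal B$ so small that $\|h_0+b+\mathbf v\|_k<\varepsilon$ on $\mathcal B$.

By \eqref{solve} and fact (ii) of the Introduction, $\Phi(\mathbf v(e,z))$ vanishes for $r\ge r_1$, and on $[0,r_1]$ it equals
\[
\Theta(e,z):=e-\xi(e,z)+\chi\Phi_0(\mathbf v(e,z)),\qquad(e,z)\in\mathcal B .
\]
The last two terms are $C^1$ maps into $C^{n+1}[0,r_1]$. So $\Theta:\mathcal B\to C^n[0,r_1]$ is $C^1$, and $D_e\Theta$ is a compact perturbation of the inclusion of $Y^n$. Thus $D_e\Theta$ is Fredholm, and the range of $D\Theta$ is closed and has finite codimension.

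Choose $p_0=(e_0,z_0)\in\mathcal B$ at which this codimension is least. Let $\mathcal R$ be the range of $D\Theta(p_0)$. Let $\mathsf P$ be a bounded projection onto $\mathcal R$, with kernel $\mathcal E$. For $p$ near $p_0$, $\mathsf PD\Theta(p)$ maps onto $\mathcal R$. So the range of $D\Theta(p)$ and $\mathcal E$ together span $C^n[0,r_1]$. By minimality their intersection is zero. Consequently,
\begin{equation}\label{rank}
\text{$\Theta$ is constant on any $C^1$ path near $p_0$ on which $\mathsf P\Theta$ is constant.}
\end{equation}

The range of $D_e\Theta(p_0)$ has finite codimension $q$ in $\mathcal R$. The functions in $C_c^\infty(G_0)$ whose supports have diameter less than any given positive number span a dense subspace of $Z^n$. So there are $z_1,\dots,z_q\in C_c^\infty(G_0)$, with arbitrarily small supports, whose images under $D_z\Theta(p_0)$ span a complement of that range in $\mathcal R$. Put
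\[
G=G_0-\bigcup_i\operatorname{supp}z_i .
\]
We may assume that $\Hm(\partial K-G)<\varepsilon$.

The derivative of $\mathsf P\Theta$ at $p_0$ along $Y^n\times\operatorname{span}\{z_i\}$ maps onto $\mathcal R$, and has finite-dimensional kernel. The implicit function theorem therefore gives a ball $\mathcal O\subset C^n_0(G)$ and a $C^1$ map
\[
p(z)=\Big(e(z),\;z_0+z+\sum_i\tau_i(z)z_i\Big),\qquad z\in\mathcal O,\qquad p(0)=p_0,
\]
on which $\mathsf P\Theta$ is constant. By \eqref{rank}, $\Theta(p(z))=\Theta(p_0)$. Define
\[
h=h_0+b+\mathbf v(p_0),\qquad W(z)=\mathbf v(p(z))-\mathbf v(p_0)-z .
\]
On $G_0$ the function $\mathbf v$ agrees with its $Z$-component, so (i) holds. Also $K_{h+z+W(z)}=\Omega_{b+\mathbf v(p(z))}$. By \eqref{Phi} all these sets have the same function $g$, which gives (ii).

To prove (iii), let $\Sigma_j'$ be the closure of $\{x\in\Sigma_j:\zeta_j(x)>0\}$. For each set in the family, $\Sigma_j'$ is exactly the set of boundary points near which the boundary is of class $C^{\kappa_j-1}$ but not of class $C^{\kappa_j}$. So a congruence between two members maps each $\Sigma_j'$ onto itself. It therefore fixes the centre of the smallest ball containing $\Sigma_j'$. For small $\delta'$ these centres affinely span $\R^m$, by Lemma \ref{probes}(iii). Hence the congruence is the identity, and the two parameters agree by (i). \hfill$\square$

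\medskip
\noindent\emph{Proof of Theorem \ref{the2}.}
By the choice of $x_*$ we may assume that $r_1>\operatorname{diam}K_h-\varepsilon$. The implicit function theorem used above also solves $\mathsf P\Theta(p)=\mathsf P\Theta(p_0)+\mathsf P\varphi$ for small $\varphi$. Take $h'=h_0+b+\mathbf v(p)$. Then $g_{K_{h'}}-g_{K_h}$ vanishes for $r\ge r_1$, and on $[0,r_1]$ it equals $\Theta(p)-\Theta(p_0)\in\varphi+\mathcal E$. \hfill$\square$

\section{Analysis of an example}\label{sec3}

Let $K=B(0;1)$, and let $\|h\|_1\le\varepsilon$ with $\varepsilon$ small. Then
\begin{align*}
|K_h|&=|K|+\int_{\partial K}h+O(\varepsilon^2),\\
\mathrm{Per}(K_h)&=\mathrm{Per}(K)+(m-1)\int_{\partial K}h+O(\varepsilon^2).
\end{align*}
The first order terms cancel in the isoperimetric deficit of $K_h$, which is therefore $O(\varepsilon^2)$.

Let $\Omega$ be any bounded open set which is isoheat to $K_h$. Then $|\Omega|=|K_h|$. By \cite{MPPP}, $(\pi/t)^{1/2}(|\Omega|-H_\Omega(t))$ is bounded as $t\downarrow0$ only if $\Omega$ has finite perimeter, and it then tends to $\mathrm{Per}(\Omega)$. So $\Omega$ and $K_h$ have the same deficit. The quantitative isoperimetric inequality \cite{FMP} bounds the distance in measure to a ball of the same volume by a constant times the square root of the deficit. Hence there is a point $x\in\R^m$ with
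\[
|\Omega\triangle B(x;1)|\le C\varepsilon ,
\]
where $C$ depends only on $m$.

Taking $h=0$ recovers the fact that the ball is determined by its heat content, up to translations and null sets. So $h$ cannot be omitted from Theorem \ref{the1}. For general $h$, the whole isoheat class of $K_h$ lies within $C\varepsilon$ of the translates of $K$. Nevertheless, by Theorem \ref{the1}, the ball is a $C^k$ limit of convex bodies whose isoheat classes are infinite-dimensional.

\end{document}
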